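\documentclass{amsart}
\usepackage{amssymb,hyperref}
\title{Defining the recursively enumerable degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\D}{\mathcal D}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{abstract}
A Turing degree $\dg c$ is recursively enumerable if and only if, for every
$\dg u$, no degree in the interval $[\dg u,\dg c\vee\dg u)$ bounds all the
minimal covers of $\dg u$ below $\dg c\vee\dg u$. The same condition defines
the recursively enumerable degrees, without parameters, in the ordering of
the degrees below $\dg 0'$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{intro}

The $\omega$-models of Reverse Mathematics are the ideals of the Turing
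degrees, and axioms translate into recursion-theoretic closure properties of
these ideals. It was by constructing an ideal that Ambos-Spies,
Kjos-Hanssen, Lempp and Slaman \cite{AKLS} separated DNR from WWKL$_0$. The
difference between the two axioms later proved to be visible in the ordering
alone: DNR has an $\omega$-model whose degrees form a chain \cite{CGM},
while in an $\omega$-model of WWKL$_0$ every nonzero degree is incomparable
with some other degree \cite{Conidis}. This is an instance of an old
question: which notions of recursion theory can be recovered from Turing
reducibility? We consider the notion that underlies both diagonal
nonrecursiveness and Martin-L\"of randomness, namely recursive enumerability.

Let $\D$ be the ordering of all Turing degrees. Cooper announced definitions
in $\D$ of the jump \cite{Cooper} and later of the r.e.\ degrees, but the
theorem on which they rested was refuted by Shore and Slaman \cite{SS2}. The
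jump was shown to be definable in \cite{SS1}, and again in \cite{Shore2}. The
recent rigidity theorem \cite{Rigid}, combined with work of Slaman and Woodin,
makes $\D$ biinterpretable with second-order arithmetic. It therefore yields
a definition of the r.e.\ degrees in $\D$, by way of coded models of
arithmetic. It does not yield a natural one in the sense of \cite{Shore1},
that is, a direct order-theoretic condition.

For the ordering $\D(\le\dg 0')$ of the degrees below $\dg 0'$, less is
known. Slaman and Woodin \cite{SW} showed in 1986 that the r.e.\ degrees are
definable there from finitely many parameters. Slaman and Soskova \cite{SlSo}
extended this to all arithmetical relations on these degrees. Whether the
r.e.\ degrees are definable in $\D(\le\dg 0')$ without parameters has, to our
knowledge, remained open. We show that they are. The definition is a short
statement about minimal covers, and it is correct in $\D$ as well.

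\begin{df}\label{notation}
Strings are elements of $\omega^{<\omega}$, and $\sigma\subseteq\tau$ means
that $\sigma$ is an initial segment of $\tau$. In that case the terms of
$\tau$ at positions $\ge|\sigma|$ are \emph{new over} $\sigma$. We identify
finite objects with their codes, and sets with their characteristic
functions.

Let $\Phi_i$, $i\in\omega$, list the $\{0,1\}$-valued Turing functionals, and
let $V_e^X$ be the $e$th set r.e.\ in $X$. For a string $f$ and a finite or
infinite sequence $X$, let $\Phi_i^{f\oplus X}$ be the binary string output
within $|f|$ steps, stopping at the first query outside the domain of the
oracle. The finite sets $V_e^f$ and $V_e^{f\oplus X}$ are defined likewise.
All of these are monotone in the oracles.

A finite or infinite binary sequence $Y$ \emph{decides} a set $V$ of binary
strings if some finite $\sigma\subseteq Y$ either lies in $V$ or has no
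extension in $V$. It is \emph{1-generic relative to $G$} if it decides every
$V_e^G$. Such a $Y$ is infinite, and it is well known that the sequence $Y_0$
of its even bits satisfies $G<_TG\oplus Y_0<_TG\oplus Y$.
\end{df}

\begin{df}
A degree $\dg m$ is a \emph{minimal cover} of $\dg u$ if $\dg u<\dg m$ and no
degree lies strictly between them. Let $\psi(\dg x,\dg c)$ be the statement
\begin{quote}
whenever $\dg x\le\dg u\le\dg v<\dg c\vee\dg u$, there is a minimal cover
$\dg m$ of $\dg u$ such that $\dg m\le\dg c\vee\dg u$ and
$\dg m\not\le\dg v$.
\end{quote}
This can be written as a $\Pi_3$ formula in the language $\{\le\}$.
\end{df}

Apart from textbook facts, we use one result from the literature. It is due
to Durrant, Lewis-Pye, Ng and Riley; the case of r.e.\ $\dg v$ was treated
earlier by Ishmukhametov \cite{Ish}. It is stated in \cite{DLNR} for
$\dg u=\dg 0$, and we use its relativization.

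\begin{thm}[\cite{DLNR}]\label{meet}
If $\dg u\le\dg v<\dg a$ and $\dg a$ is r.e.\ in $\dg u$, then there is a
minimal cover $\dg m$ of $\dg u$ with $\dg m\le\dg a$ and
$\dg m\not\le\dg v$.
\end{thm}

Our work goes into the converse. The next two theorems are proved in
Sections \ref{warm} and \ref{main}, respectively. Both proofs relativize.

\begin{thm}\label{reduce}
If $C$ does not have r.e.\ degree, then there is $G\le_TC''$ such that
$C\le_TG'$ and the degree of $G\oplus C$ is not r.e.\ in $G$.
\end{thm}

\begin{thm}\label{tech}
Suppose that $C\le_T\emptyset'$ does not have r.e.\ degree. Then there are
$G\le_T\emptyset'$ and $B$ with $G\le_TB<_TG\oplus C$ such that, for every
set $M\le_TG\oplus C$, either $M\le_TB$ or $G\oplus M$ computes a set which
is 1-generic relative to $G$.
\end{thm}

\begin{thm}\label{definable}\
\begin{enumerate}
\item A degree $\dg c\le\dg 0'$ is r.e.\ if and only if
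$\D(\le\dg 0')\models\psi(\dg 0,\dg c)$.
\item Let $\mathcal I$ be $\D$, or any ideal of $\D$ closed under the jump.
For $\dg x\le\dg c$ in $\mathcal I$, the degree $\dg c$ is r.e.\ in $\dg x$
if and only if $\mathcal I\models\psi(\dg x,\dg c)$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), put $\dg x=\dg 0$. Each structure in question is an ideal, so joins
and minimal covers have the same meaning there as in $\D$. If $\dg c$ is
r.e.\ in $\dg x$ and $\dg u\ge\dg x$, then $\dg c\vee\dg u$ is r.e.\ in
$\dg u$. Hence $\psi(\dg x,\dg c)$ holds by Theorem \ref{meet}.

Suppose that $\dg c$ is not r.e.\ in $\dg x$. There is $\dg y\ge\dg x$ such
that $\dg y'$ belongs to the structure, $\dg c\le\dg y'$, and
$\dg c\vee\dg y$ is not r.e.\ in $\dg y$. Indeed, in (1) we take
$\dg y=\dg 0$, and in (2) we apply Theorem \ref{reduce} relative to $\dg x$.
Now apply Theorem \ref{tech} relative to $\dg y$. It gives $\dg u,\dg v$ with
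$\dg y\le\dg u\le\dg v<\dg c\vee\dg u\le\dg y'$, such that every degree in
$[\dg u,\dg c\vee\dg u]$ is either below $\dg v$ or computes a set 1-generic
relative to $\dg u$. A minimal cover of $\dg u$ computes no such set. So
$\psi(\dg x,\dg c)$ fails.
\end{proof}

In particular, every automorphism of $\D(\le\dg 0')$ maps the r.e.\ degrees
onto themselves. Part (2) also recovers the definability of the jump, since
$\dg x'$ is the greatest degree r.e.\ in $\dg x$.

Part (2) says that $\psi$ is correct in every $\omega$-model of ACA$_0$. Here
ACA$_0$ cannot be weakened to DNR. The model in \cite{CGM} is an initial
segment $\dg 0<\dg a_1<\dg a_2<\cdots$, and it satisfies
$\psi(\dg 0,\dg a_1)$ although the minimal degree $\dg a_1$ is not r.e. We do
not know what happens for WWKL$_0$ or WKL$_0$.

The proof of Theorem \ref{tech} draws on several earlier ideas. Hiding
information along the initial segments of a set, among false entries, comes
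from Posner and Robinson \cite{PR} and from Kumabe--Slaman forcing
\cite{SS1}. Ruling out minimal degrees by making them compute 1-generic sets
is the method of Chong and Jockusch \cite{CJ}. Definition \ref{dead} is a
form of the $\Sigma_1$-dense sets of Chong and Downey \cite{CD}.

\section{Warm-up}\label{warm}

Here we prove Theorem \ref{reduce}. The argument shows, in a simple setting,
how the hypothesis on $C$ will be used. We start with a version of the
Modulus Lemma.

\begin{df}
Let $F$ be a set of pairs $(\beta,w)$ with $\beta\in2^{<\omega}$ and
$w\in\omega$. It is \emph{sound} for $C$ if $\beta\subseteq C$ for all
$(\beta,w)\in F$. It is \emph{unbounded} if it contains pairs with
arbitrarily long $\beta$.
\end{df}

\begin{lem}\label{modulus}
The degree of $G\oplus C$ is r.e.\ in $G$ if and only if there is a set $F$
which is $\Pi^0_1$ in $G$, is sound for $C$, and has an unbounded subset
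r.e.\ in $G\oplus C$.
\end{lem}

\begin{proof}
Suppose that $G\oplus E\equiv_TG\oplus C$, where $E$ has a $G$-recursive
enumeration $(E_s)$. Fix a reduction of $C$ to $G\oplus E$. Put $(\beta,s)$
in $F$ if the reduction outputs $\beta$ in $s$ steps from $G\oplus E_s$, and
no number whose absence from $E_s$ it uses ever enters $E$. This set is
$\Pi^0_1$ in $G$, sound, unbounded, and recursive in $G\oplus C$.

Conversely, let $F$ and an unbounded subset $F_0$ be given. Enumerate the
complement of $F$ recursively in $G$. Let $a(x,s)=\beta(x)$, where
$(\beta,w)$ is the pair of least code which has $|\beta|>x$ and has not been
enumerated by stage $s$.

Given $x$, the oracle $G\oplus C$ can find a pair in $F_0$ with $|\beta|>x$.
It can then find a stage by which all pairs $(\beta',w')$ of smaller code
with $\beta'\not\subseteq C$ have been enumerated; there is such a stage by
soundness. From that stage on, $a(x,s)=C(x)$. Hence
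\[E=\{(x,s):\exists t>s\ \ a(x,t)\ne a(x,s)\}\]
is recursive in $G\oplus C$. It is r.e.\ in $G$, and $G\oplus E$ computes
$C(x)$ as $a(x,s)$ for any $(x,s)\notin E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
We build $G=\bigcup_ng_n$, starting with $g_0=\emptyset$. At stage
$n=\la a,b\ra$, let $E_n$ be the recursive set of binary strings
$f\supseteq g_n$ such that $f(\la x,y\ra)=C(x)$ whenever $x<n$ and
$|g_n|\le\la x,y\ra<|f|$. Let $F_n$ be the $\Pi^0_1$ set of pairs
$(\beta,\la w,f\ra)$ such that $f\in E_n$ and no $f'\supseteq f$ in $E_n$ has
$(\beta,w)\in V_a^{f'}$.

\emph{Case 1.} Some $(\beta,\la w,f\ra)\in F_n$ has $\beta\not\subseteq C$.
Choose such an $f$.

\emph{Case 2.} Case 1 fails, and some $f\in E_n$ has
$V_a^f\cap V_b^{f\oplus C}\ne\emptyset$. Choose such an $f$.

If neither case holds, put $f=g_n$. Let $g_{n+1}$ be a proper extension of
$f$ in $E_n$.

Then $G\le_TC''$. As $E_{n+1}\subseteq E_n$, all sufficiently long initial
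segments of $G$ lie in $E_n$. Thus $C(x)=\lim_yG(\la x,y\ra)$, and so
$C\le_TG'$.

Suppose that the degree of $G\oplus C$ is r.e.\ in $G$. By Lemma
\ref{modulus} there are $a,b$ such that the complement of $V_a^G$ is sound
and $V_b^{G\oplus C}$ is an unbounded subset of that complement. Then neither
case held at stage $n=\la a,b\ra$. Since Case 1 failed, $F_n$ is sound. Since
Case 2 failed,
\[\{(\beta,\la w,f\ra):f\in E_n\text{ and }(\beta,w)\in V_b^{f\oplus C}\}\]
is a subset of $F_n$. It is unbounded and r.e.\ in $C$. By Lemma
\ref{modulus} with recursive $G$, the set $C$ has r.e.\ degree, a
contradiction.
\end{proof}

\section{The main theorem}\label{main}

We now prove Theorem \ref{tech}. Let $K=\emptyset'$, with recursive
enumeration $(K_s)$, and fix $C\le_TK$ not of r.e.\ degree.

The function $G$ will be a list of instructions. Some of them tell
$M_i=\Phi_i^{G\oplus C}$ how to compute a sequence $Y_i$, which we try to
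make 1-generic relative to $G$. If $M_i$ is total, the attempt can fail only
because a certain r.e.\ set distinguishes the true initial segments of $M_i$
from the false ones. We also copy $M_i$ into a second function $H$, and that
r.e.\ set supplies $\Pi^0_1$ confirmations that the copies are correct. If
$G\oplus H$ computed $C$, these confirmations would give a set $F$ as in
Lemma \ref{modulus}.

Three further devices are needed. Dead strings allow us to code $H$ into
$G\oplus C$ while keeping our questions r.e. A tree of guesses deals with
partial $M_i$. Finally, the construction inspects its own recursive
approximations, and this is what keeps it below $K$.

\begin{df}[Dead strings]\label{dead}
Call $W\subseteq2^{<\omega}$ \emph{dense} if it is r.e., is closed under
extension, and meets every r.e.\ set of binary strings that contains all
initial segments of $C$. We say that $C$ has \emph{type I} if some dense $W$
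contains no initial segment of $C$, and in that case we fix such a $W$.
Otherwise $C$ has \emph{type II}, and we let $W=2^{<\omega}$, which is dense.
The members of $W$ are called \emph{dead}.
\end{df}

\begin{lem}\label{separate}
Suppose that $C$ has type II, $U$ is r.e., and $Z$ is r.e.\ in $C$ and
disjoint from $U$. Then some r.e.\ set $Z_1\supseteq Z$ is disjoint from $U$.
\end{lem}

\begin{proof}
Let $Z=V_e^C$. The set of $\lambda\in2^{<\omega}$ with
$V_e^\lambda\cap U\ne\emptyset$ is r.e., is closed under extension, and
contains no initial segment of $C$. So it is not dense: it misses some r.e.\
set $S$ containing all initial segments of $C$. Take
$Z_1=\bigcup_{\lambda\in S}V_e^\lambda$.
\end{proof}

\begin{df}[Instructions and reports]
The terms of $G$ are \emph{instructions}, of two kinds.
\begin{itemize}
\item A \emph{message in channel $i$} is a triple $(i,\lambda,\tau)$ with
$\lambda,\tau\in2^{<\omega}$. It is read as ``if $\lambda\subseteq M_i$,
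append $\tau$ to $Y_i$''.
\item An \emph{axiom} is a pair $(\lambda,\eta)$ with
$\lambda\in2^{<\omega}$ and $\eta\in\omega^{<\omega}$. It is read as ``if
$\lambda\subseteq C$, then $\eta\subseteq H$''. It is \emph{dead} if
$\lambda$ is dead.
\end{itemize}
In both cases $\lambda$ is the \emph{label}. The terms of $H$ are
\emph{reports}, that is, pairs $(\theta,\mu)$ of binary strings. We call
$\theta$ the \emph{tag}. A report with $|\theta|=i+1$ is read as
``$\mu\subseteq M_i$''.

Write $M_i(f)=\Phi_i^{f\oplus C}$. For a sequence $f$ of instructions and a
binary sequence $X$, let $Y_i(f,X)$ be the concatenation, in order, of the
strings $\tau$ from those terms $(i,\lambda,\tau)$ of $f$ that have
$\lambda\subseteq X$. Once $G$ is built, we put
$M_i=\bigcup_{f\subseteq G}M_i(f)$ and $Y_i=Y_i(G,M_i)$.
\end{df}

\begin{df}[Requirements and states]
The requirements $Q_0,Q_1,\ldots$, in order of priority, are
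\begin{align*}
Q_{2j}=N_j&:\quad\Phi_j^{G\oplus H}\ne C,\\
Q_{2\la i,e\ra+1}=R_{i,e}&:\quad Y_i\text{ decides }V_e^G.
\end{align*}
Not every $R_{i,e}$ will be met. Note that $i<k$ if $Q_k=R_{i,e}$.

A \emph{state} consists of a triple $(g,h,\gamma)$ and a status for each
requirement. Here $g$, $h$ and $\gamma$ are intended to be initial segments
of $G$, $H$ and $C$. The status is \emph{idle}, \emph{ready} or \emph{done},
and almost all requirements are idle. A requirement $Q_k=R_{i,e}$ carries a
binary string $\sigma_k$ when it is ready, and a binary string $\kappa_k$
when it is done.

In a given state, $I_m$ is the set of instructions permitted by
$Q_0,\ldots,Q_{m-1}$. It contains all axioms. It contains a message
$(i,\lambda,\tau)$ if and only if every $Q_k$ of the form $R_{i,e}$ with
$k<m$ is done and has $\kappa_k\subseteq\lambda$. Thus
$I_{m+1}\subseteq I_m$. If $Q_k=R_{i,e}$ is not done, then $I_{k+1}$ contains
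no message in channel $i$.
\end{df}

\begin{df}\label{question}
Suppose that $Q_k=R_{i,e}$ is ready, and let $\mu\in2^{<\omega}$. A string
$f'\supseteq f$ is a \emph{$k$-hit} for $(f,\mu)$ if
\begin{enumerate}
\item its instructions new over $f$ lie in $I_k$,
\item those among them in channel $i$ have labels extending $\mu$, and
\item $V_e^{f'}$ contains an extension of $\sigma_k$.
\end{enumerate}
Let $U_k$ be the r.e.\ set of pairs $(f,\mu)$ that have a $k$-hit all of
whose new axioms are dead. A binary string $\gamma$ \emph{seals} $(k,f,\mu)$
if $(f,\mu)$ has no $k$-hit in which every new axiom is dead or has a label
extending $\gamma$.
\end{df}

\begin{lem}\label{seal}
If $(f,\mu)\notin U_k$, then every sufficiently long $\gamma\subseteq C$
seals $(k,f,\mu)$.
\end{lem}

\begin{proof}
The strings that do not seal $(k,f,\mu)$ form an r.e.\ set closed under
initial segments. If the lemma failed, this set would contain all initial
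segments of $C$, and hence a dead string $\gamma$. All extensions of
$\gamma$ are dead, so we would have $(f,\mu)\in U_k$.
\end{proof}

The next two definitions refer to the state at the beginning of stage $n$,
whose triple is $(g_n,h_n,\gamma_n)$. For binary strings, $\theta$ is
\emph{left of} $\rho$ if $\theta\rs y=\rho\rs y$ and $\theta(y)<\rho(y)$ for
some $y$ in the domain of both.

\begin{df}[Admissible pairs]\label{admissible}
Define $\delta_n\in2^n$ by recursion on $i<n$. Put $\delta_n(i)=0$ if
$|\mu|\le|M_i(g_n)|$ for every report $(\theta,\mu)$ in $h_n$ whose tag is
$\delta_n\rs i$ followed by $0$. Otherwise put $\delta_n(i)=1$.

Let $\rho\in2^m$. If $k<m$, $Q_k=R_{i,e}$ is ready and $\rho(i)=0$, then we
say that $k$ \emph{guards} the reports with tag $\rho\rs(i+1)$, with respect
to $\rho$. A string $f$ \emph{confirms} a report $(\theta,\mu)$ guarded by
$k$ if $(f,\nu)\notin U_k$ for every $\nu\ne\mu$ of length $|\mu|$. This is a
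$\Pi^0_1$ condition. (For each $i$, at most one $R_{i,e}$ will be ready at
any time.)

For $m\le n$, a pair $(f,p)$ is \emph{admissible} for $Q_m$ at stage $n$ if
the following hold.
\begin{itemize}
\item[(A1)] $f\supseteq g_n$, $p\supseteq h_n$, and the instructions of $f$
new over $g_n$ lie in $I_{m+1}$.
\item[(A2)] Every axiom $(\lambda,\eta)$ of $f$ new over $g_n$ is dead, or
has $\gamma_n\subseteq\lambda$ and $\eta\subseteq p$.
\item[(A3)] There is $\rho=\delta_{n'}\rs m$, with $m\le n'\le n$, such that,
among the reports of $p$ new over $h_n$, none has its tag left of $\rho$, and
$f$ confirms all those that are guarded with respect to $\rho$.
\end{itemize}
The pair $(g_n,h_n)$ is always admissible.
\end{df}

\begin{df}[Opportunities and proposals]\label{opportunity}
We list the cases in which $Q_m$ has an \emph{opportunity} at $(f,p)$,
together with the response to each.
\begin{itemize}
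\item[(O1)] $Q_m=N_j$ is idle and $\Phi_j^{f\oplus p}\not\subseteq C$.
Declare $Q_m$ done.
\item[(O2)] $Q_m=R_{i,e}$ is idle, every $R_{i,e'}$ of higher priority is
done, and no label in channel $i$ of $f$ is longer than $M_i(f)$. Declare
$Q_m$ ready, with $\sigma_m=Y_i(f,M_i(f))$.
\item[(O3)] $Q_m=R_{i,e}$ is ready, and $(f,\mu)\notin U_m$ for some
$\mu\subseteq M_i(f)$. Declare $Q_m$ done, with $\kappa_m=\mu$.
\item[(O4)] $Q_m=R_{i,e}$ is ready, and $(f,\mu)\in U_m$ for some
$\mu\not\subseteq M_i(f)$ with $|\mu|\le|M_i(f)|$. Take an $m$-hit $f'$ for
$(f,\mu)$ whose new axioms are dead, and take $\tau$ with
$\sigma_m\tau\in V_e^{f'}$. Let $f^*$ be $f'$ followed by the message
$(i,M_i(f),\tau)$. Declare $Q_m$ done, with $\kappa_m=\emptyset$.
\end{itemize}
In cases (O1)--(O3), let $f^*=f$.

To \emph{complete} a triple $(f,p,\gamma)$ at stage $n$, first append to $p$
the report $(\emptyset,\emptyset)$ and the reports
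$(\delta_n\rs(i+1),M_i(g_n))$ for all $i<n$ with $\delta_n(i)=0$. Call the
result $p^+$. Then let $f^+$ be $f$ followed by the axiom $(\gamma,p^+)$. The
completion is $(f^+,p^+,\gamma)$.

An opportunity for $Q_m$ at an admissible pair $(f,p)$ gives rise to a state,
called a \emph{proposal of $Q_m$}, as follows. Using Lemma \ref{seal}, choose
$\gamma$ with $\gamma_n\subseteq\gamma\subseteq C$ that seals every
$(k,f,\nu)$ involved in the confirmations in (A3). In case (O3), let it seal
$(m,f,\mu)$ as well. The triple of the proposal is the completion of
$(f^*,p,\gamma)$. The status of $Q_m$ changes as above, requirements of lower
priority become idle, and those of higher priority are unchanged.
\end{df}

\begin{df}\label{construction}\emph{The Construction.}
We describe an algorithm with oracle $K$. By \emph{run $s$} we mean the same
algorithm executed for $s$ steps with oracle $K_s$. If run $s$ reaches stage
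$n$, we write $(g_n[s],h_n[s],\gamma_n[s])$ for its triple there. By the
Recursion Theorem, the algorithm may refer to its own runs.

Initially $g_0=h_0=\gamma_0=\emptyset$, and all requirements are idle.

\noindent\emph{Stage $n$.} The first standing proposal is the completion of
$(g_n,h_n,\gamma_n)$, with all statuses unchanged. Carry out substages
$m=n,n-1,\ldots,0$, in this order.

\noindent\emph{Substage $m$.} Let $u$ exceed every number about which the
oracle has been asked since the algorithm began. Find the least $t$ with
$K_t\rs u=K\rs u$. Now $Q_m$ \emph{inspects} the pair $(g_n,h_n)$ and all
pairs $(g_l[s],h_l[s])$ produced by the runs $s<t$. If $Q_m$ has an
opportunity at an inspected pair which is admissible for it, replace the
standing proposal by a corresponding proposal of $Q_m$.

After substage $0$, the standing proposal becomes the state for stage $n+1$.
If it is a proposal of $Q_m$, we say that $Q_m$ \emph{acts} at stage $n$.

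Let $G=\bigcup_ng_n$ and $H=\bigcup_nh_n$.

\noindent\emph{End of Construction.}
\end{df}

Only finitely many pairs are inspected at each stage. Admissibility,
opportunities and sealing are uniformly decidable from $K$, and the searches
in Definition \ref{opportunity} terminate. Hence every stage ends, and $G$
and $H$ are total functions recursive in $K$.

We will often use the following observation. If $k\le n$ and none of
$Q_0,\ldots,Q_k$ acts at stage $n$, then the standing proposal is not
replaced at substages $k,\ldots,0$. So $Q_k$ has no opportunity at any
admissible pair it inspects, and in particular none at $(g_n,h_n)$.

The remaining lemmas verify the Construction.

\begin{lem}\label{basic}\
\begin{enumerate}
\item Each requirement acts finitely often.
\item For $n\le l$, every axiom $(\lambda,\eta)$ of $g_l$ new over $g_n$ is
dead, or has $\gamma_n\subseteq\lambda$ and $\eta\subseteq h_l$.
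\item At a stage at which none of $Q_0,\ldots,Q_k$ acts, every instruction
added to $G$ lies in $I_{k+1}$.
\item If $C$ has type I, then $H\le_TG\oplus C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Once the requirements of higher priority have stopped acting, a
requirement acts at most twice.

(2) Axioms enter $G$ through an admissible pair, through a hit in (O4), or
through a completion. The claim holds in each case, since the strings
$\gamma_n$ and $h_n$ only grow.

(3) A completion adds only an axiom. Suppose that $Q_m$ acts, where $m>k$. By
(A1) and Definition \ref{question}, the instructions it adds lie in
$I_m\subseteq I_{k+1}$, except perhaps for the last message
$(i,M_i(f),\tau)$ in (O4). That message lies in $I_m$ too. Indeed, since
$Q_m$ is ready, all $R_{i,e'}$ of higher priority are done, and their strings
$\kappa$ are initial segments of $M_i(f)$.

(4) No initial segment of $C$ is dead. By (2), each axiom $(\lambda,\eta)$ of
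$G$ with $\lambda\subseteq C$ therefore has $\eta\subseteq H$. The
completions supply such axioms with arbitrarily long $\eta$.
\end{proof}

By (1), each requirement has a final status. Unless a stage is indicated,
$I_m$ and $U_k$ now denote the final values of these sets.

\begin{lem}\label{generic}
If $M_i$ is total, then either some $R_{i,e}$ is finally ready, or $Y_i$ is
1-generic relative to $G$ and recursive in $G\oplus M_i$.
\end{lem}

\begin{proof}
Suppose first that some $R_{i,e}$ is not finally done, and take the one of
highest priority. By Lemma \ref{basic}(3), $G$ has only finitely many
messages in channel $i$. If $R_{i,e}$ were finally idle, then (O2) would hold
at $(g_n,h_n)$ for all large $n$. So it is finally ready.

Now suppose that all $R_{i,e}$ are finally done, and fix $Q_k=R_{i,e}$. When
$Q_k$ last became ready, no label in channel $i$ was longer than the part of
$M_i$ computed so far. Thus the messages then present contribute exactly
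$\sigma_k$ to $Y_i$. Let the last action of $Q_k$ use the pair $(f,p)$ at
stage $n$. By Lemma \ref{basic}(3) and (A1), $f$ has no further messages in
channel $i$.

If the action was by (O4), then the new messages of $f'$ in channel $i$ have
labels incompatible with $M_i$, and the last message of $f^*$ contributes
$\tau$. So $Y_i$ extends $\sigma_k\tau\in V_e^G$.

If it was by (O3), then $\gamma_{n+1}$ seals $(k,f,\mu)$. By Lemma
\ref{basic}, all instructions of $G$ new over $f$ lie in $I_k$, those in
channel $i$ have labels extending $\kappa_k=\mu$, and the axioms among them
are dead or have labels extending $\gamma_{n+1}$. So $V_e^G$ contains no
extension of $\sigma_k$.

Hence $Y_i$ decides every $V_e^G$. In particular it is infinite, and so it is
recursive in $G\oplus M_i$.
\end{proof}

Let $\delta\in2^\omega$ be the \emph{true path}: $\delta\rs m$ is the
leftmost string of length $m$ extended by infinitely many $\delta_n$. For
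each $m$, fix $m^*\ge m$ such that no $\delta_n$ with $n\ge m^*$ is left of
$\delta\rs m$. Then
\begin{itemize}
\item[$(*)$] any $\rho$ used in (A3) by a requirement of index at least $m^*$
either extends $\delta\rs m$ or has $\delta\rs m$ to its left.
\end{itemize}

\begin{lem}\label{left}
For each $m$, only finitely many terms of $H$ have tags left of
$\delta\rs m$. If $M_i$ is total, then $\delta(i)=0$.
\end{lem}

\begin{proof}
Completions at stages $n\ge m^*$ add no such term. By $(*)$ and (A3), neither
do the pairs used by requirements of index at least $m^*$. The remaining
requirements act finitely often.

Suppose that $M_i$ is total and $\delta(i)=1$. The tag $(\delta\rs i)0$ is
left of $\delta\rs(i+1)$, so it occurs only finitely often in $H$. Hence
$\delta_n(i)=0$ for all large $n$ with $\delta\rs i\subseteq\delta_n$. This
contradicts $\delta(i)=1$.
\end{proof}

\begin{lem}\label{correct}
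Suppose that $Q_k=R_{i,e}$ is finally ready and $\delta(i)=0$, and let
$\theta=\delta\rs(i+1)$. Then all but finitely many terms of $H$ of the form
$(\theta,\mu)$ satisfy $\mu\subseteq M_i$. If moreover $M_i$ is total, then
$M_i\le_TH$.
\end{lem}

\begin{proof}
Consider a report $(\theta,\mu)$ added at a stage $n\ge k$ by which all
requirements of index at most $\max\{k,(i+1)^*\}$ have stopped acting. If it
comes from a completion, then $\mu\subseteq M_i$. Otherwise it comes from a
pair $(f,p)$ used by an acting requirement. Let $\rho$ be as in (A3). Since
$\theta$ is not left of $\rho$, we get $\theta\subseteq\rho$ from $(*)$. So
$k$ guards the report, and $\gamma_{n+1}$ seals $(k,f,\nu)$ for every
$\nu\ne\mu$ of length $|\mu|$.

Take $l>n$ with $\theta\subseteq\delta_l$. Then $|\mu|\le|M_i(g_l)|$. Let
$\nu=M_i(g_l)\rs|\mu|$. Since (O3) fails for $Q_k$ at $(g_l,h_l)$, there is a
$k$-hit $f'$ for $(g_l,\nu)$ whose new axioms are dead. By Lemma \ref{basic},
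the instructions of $g_l$ new over $f$ lie in $I_{k+1}$, so none is in
channel $i$, and the axioms among them are dead or have labels extending
$\gamma_{n+1}$. Thus $f'$ is also a $k$-hit for $(f,\nu)$, and it shows that
$\gamma_{n+1}$ does not seal $(k,f,\nu)$. Therefore $\mu=\nu\subseteq M_i$.

If $M_i$ is total, the completions add reports $(\theta,\mu)$ with
arbitrarily long $\mu$. So $H$ computes $M_i$.
\end{proof}

The next lemma is the reason for inspecting the runs. It shows that a
requirement which has stopped acting lacks opportunities on a set of pairs
that can be described without reference to $G$.

\begin{lem}\label{catch}
For each $m$ there are an r.e.\ set $T$, a $\Pi^0_1$ set $P$, and a set
$T^*\subseteq T\cap P$ which is r.e.\ in $C$, such that
\begin{enumerate}
\item with the final statuses, $Q_m$ has no opportunity at any pair in
$T\cap P$, and
\item $(g_l,h_l)\in T^*$ for infinitely many $l$.
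\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho=\delta\rs m$. In this proof, guarding refers to $\rho$ and to the
final statuses. By Lemmas \ref{basic}, \ref{left} and \ref{correct}, we can
choose $n_0$ with the following properties.
\begin{itemize}
\item $\rho\subseteq\delta_{n_0}$, and none of $Q_0,\ldots,Q_m$ acts at a
stage $\ge n_0$.
\item No report of $H$ new over $h_{n_0}$ has its tag left of $\rho$.
\item Every guarded report $(\theta,\mu)$ of $H$ new over $h_{n_0}$ has
$\mu\subseteq M_{|\theta|-1}$.
\end{itemize}

Let $T$ consist of the pairs $(f,p)=(g_l[s],h_l[s])$, where $l\ge n_0$, such
that
\begin{itemize}
\item[(a)] run $s$ has the true state at stage $n_0$, and none of
$Q_0,\ldots,Q_m$ acts in it at stages $n_0,\ldots,l-1$;
\item[(b)] for $n_0\le n\le l$, the pair $(f,p)$ satisfies (A1) and (A2) for
the triple $(g_n[s],h_n[s],\gamma_n[s])$ and the final set $I_{m+1}$;
\item[(c)] no report of $p$ new over $h_{n_0}$ has its tag left of $\rho$.
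\end{itemize}
In (b), ``dead'' has its true meaning. This is an r.e.\ property, so $T$ is
r.e. By Lemma \ref{basic} and the choice of $n_0$, $T$ contains $(g_l,h_l)$
for all $l\ge n_0$.

Let $P$ be the $\Pi^0_1$ set of pairs $(f,p)$, with $p\supseteq h_{n_0}$,
such that $f$ confirms every guarded report of $p$ new over $h_{n_0}$. Let
$T^*$ be the set of $(f,p)\in T$ such that every guarded report
$(\theta,\mu)$ of $p$ new over $h_{n_0}$ has
$\mu\subseteq M_{|\theta|-1}(f)$. Then $T^*$ is r.e.\ in $C$. If $l\ge n_0$
and $\rho\subseteq\delta_l$, then $(g_l,h_l)\in T^*$, by the definition of
$\delta_l$ and the last property of $n_0$. This proves (2).

\smallskip
\noindent\emph{Claim. Let $k\le m$ and $(f,p)\in T$. Suppose that $f$
confirms every report of $p$, new over $h_{n_0}$, that is guarded by some
$k'<k$. Then $Q_k$ has no opportunity at $(f,p)$.}
\smallskip

Let $l$ and $s$ witness that $(f,p)\in T$. Let $n$ be the greatest number in
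$[n_0,l]$ such that run $s$ has the true state at stage $n$. By (b), (c) and
the hypothesis, $(f,p)$ is admissible for $Q_k$ at stage $n$ of the
Construction; in (A3) we use $\rho\rs k=\delta_{n_0}\rs k$. It remains to
show that $Q_k$ inspects $(f,p)$ at that stage.

If $n=l$, then $(f,p)=(g_n,h_n)$, which is inspected. Suppose that $n<l$.
None of $Q_0,\ldots,Q_k$ acts at stage $n$, either in the Construction or in
run $s$. So in both, the state at stage $n+1$ is the proposal standing when
substage $k$ of stage $n$ begins. These two states differ, by the choice of
$n$. The algorithm is deterministic, so some oracle question asked by the
Construction before that substage is answered differently by $K_s$. With $u$
and $t$ as in that substage, we have $K_s\rs u\ne K\rs u$, and hence $s<t$.
So $(f,p)$ is inspected, and the Claim is proved.

The case $k=m$ of the Claim gives (1). Finally, let $(f,p)\in T^*$. We show
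by induction on $k<m$ that $f$ confirms the reports of $p$, new over
$h_{n_0}$, that are guarded by $k$. Let $(\theta,\mu)$ be one, so that
$Q_k=R_{i,e}$ is ready and $\mu\subseteq M_i(f)$. By the induction hypothesis
and the Claim, (O4) fails for $Q_k$ at $(f,p)$. Hence $(f,\nu)\notin U_k$ for
all $\nu\ne\mu$ of length $|\mu|$, as required. Thus $T^*\subseteq P$.
\end{proof}

\begin{lem}\label{avoid}
$C\not\le_TG\oplus H$.
\end{lem}

\begin{proof}
Suppose that $\Phi_j^{G\oplus H}=C$. Then $Q_m=N_j$ never acts, so it is
always idle. Take $T$, $P$ and $T^*$ from Lemma \ref{catch}. Let $F$ be the
set of pairs $(\beta,\la f,p,t\ra)$ such that $(f,p)$ is enumerated into $T$
within $t$ steps, $(f,p)\in P$, and $\beta=\Phi_j^{f\oplus p}$.

The set $F$ is $\Pi^0_1$. It is sound for $C$, because (O1) fails on
$T\cap P$. Its members with $(f,p)\in T^*$ form a subset which is r.e.\ in
$C$, and this subset is unbounded by Lemma \ref{catch}(2). By Lemma
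\ref{modulus}, $C$ has r.e.\ degree, a contradiction.
\end{proof}

\begin{lem}\label{typetwo}
If $C$ has type II, $M_i$ is total and $Q_m=R_{i,e}$ is finally ready, then
$M_i\le_TG$.
\end{lem}

\begin{proof}
Take $T^*$ from Lemma \ref{catch}. Let $Z$ be the set of pairs $(f,\mu)$ such
that $(f,p)\in T^*$ for some $p$, $|\mu|\le|M_i(f)|$, and
$\mu\not\subseteq M_i(f)$. It is r.e.\ in $C$, and it is disjoint from $U_m$
because (O4) fails on $T^*$. By Lemma \ref{separate}, some r.e.\ set
$Z_1\supseteq Z$ is disjoint from $U_m$.

Fix $n\ge m$ such that none of $Q_0,\ldots,Q_m$ acts at a stage $\ge n$. We
claim that
\[\mu\not\subseteq M_i\quad\Longleftrightarrow\quad
\exists f\,\bigl(g_n\subseteq f\subseteq G\text{ and }(f,\mu)\in Z_1\bigr).\]
The forward implication follows from Lemma \ref{catch}(2). For the converse,
let $\mu\subseteq M_i$ and $g_n\subseteq f\subseteq G$. Choose $l$ with
$f\subseteq g_l$ and $\mu\subseteq M_i(g_l)$. Since (O3) fails at
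$(g_l,h_l)$, there is an $m$-hit for $(g_l,\mu)$. By Lemma \ref{basic}(3), it
is also an $m$-hit for $(f,\mu)$. In type II every axiom is dead, so
$(f,\mu)\in U_m$, and hence $(f,\mu)\notin Z_1$.

Thus $G$ enumerates the binary strings that are not initial segments of
$M_i$. It computes $M_i\rs x$ by waiting until all but one of the strings of
length $x$ have appeared.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Let $B=G\oplus H$ if $C$ has type I, and let $B=G$ if $C$ has type II. By
Lemmas \ref{basic}(4) and \ref{avoid}, $G\le_TB<_TG\oplus C$.

Let $M\le_TG\oplus C$, say $M=M_i$, and suppose that $G\oplus M$ computes no
set which is 1-generic relative to $G$. By Lemma \ref{generic}, some
$R_{i,e}$ is finally ready. In type I, Lemmas \ref{left} and \ref{correct}
give $M\le_TH$. In type II, Lemma \ref{typetwo} gives $M\le_TG$. In either
case $M\le_TB$.
\end{proof}

\begin{thebibliography}{99}

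\bibitem{AKLS}
K.~Ambos-Spies, B.~Kjos-Hanssen, S.~Lempp and T.~A.~Slaman,
\emph{Comparing DNR and WWKL}, J. Symbolic Logic 69 (2004), 1089--1104.

\bibitem{CGM}
M.~Cai, N.~Greenberg and M.~McInerney,
\emph{DNR and incomparable Turing degrees}, arXiv:1504.02805.

\bibitem{CD}
C.~T.~Chong and R.~G.~Downey,
\emph{Minimal degrees recursive in 1-generic degrees},
Ann. Pure Appl. Logic 48 (1990), 215--225.

\bibitem{CJ}
C.~T.~Chong and C.~G.~Jockusch, Jr.,
\emph{Minimal degrees and 1-generic sets below $0'$},
Computation and Proof Theory, Lecture Notes in Math. 1104, Springer, 1984,
63--77.

\bibitem{Conidis}
C.~J.~Conidis, \emph{A measure-theoretic proof of Turing incomparability},
Ann. Pure Appl. Logic 162 (2010), 83--88.

\bibitem{Cooper}
S.~B.~Cooper,
\emph{The jump is definable in the structure of the degrees of unsolvability},
Bull. Amer. Math. Soc. 23 (1990), 151--158.

\bibitem{DLNR}
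B.~Durrant, A.~Lewis-Pye, K.~M.~Ng and J.~Riley,
\emph{Computably enumerable Turing degrees and the meet property},
Proc. Amer. Math. Soc. 144 (2016), 1735--1744.

\bibitem{Ish}
S.~Ishmukhametov, \emph{On a problem of Cooper and Epstein},
J. Symbolic Logic 68 (2003), 52--64.

\bibitem{Rigid}
OpenAI, \emph{Rigidity of the Turing degrees}, preprint, September 2026,
\url{https://github.com/openai/math}.

\bibitem{PR}
D.~B.~Posner and R.~W.~Robinson, \emph{Degrees joining to $0'$},
J. Symbolic Logic 46 (1981), 714--722.

\bibitem{Shore1}
R.~A.~Shore, \emph{Natural definability in degree structures},
Computability Theory and Its Applications, Contemp. Math. 257,
Amer. Math. Soc., 2000.

\bibitem{Shore2}
R.~A.~Shore, \emph{Direct and local definitions of the Turing jump},
J. Math. Log. 7 (2007), 229--262.

\bibitem{SS1}
R.~A.~Shore and T.~A.~Slaman, \emph{Defining the Turing jump},
Math. Res. Lett. 6 (1999), 711--722.

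\bibitem{SS2}
R.~A.~Shore and T.~A.~Slaman, \emph{A splitting theorem for $n$-REA degrees},
Proc. Amer. Math. Soc. 129 (2001), 3721--3728.

\bibitem{SlSo}
T.~A.~Slaman and M.~I.~Soskova,
\emph{The $\Delta^0_2$ Turing degrees: automorphisms and definability},
Trans. Amer. Math. Soc. 370 (2018), 1351--1375.

\bibitem{SW}
T.~A.~Slaman and W.~H.~Woodin, \emph{Definability in the Turing degrees},
Illinois J. Math. 30 (1986), 320--334.

\end{thebibliography}
\end{document}
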